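# The Koch–Tataru theorem with the no-slip boundary condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Navier–Stokes equations with the no-slip condition are globally well posed for small data in $BMO^{-1}$. The result holds in the half-space and in bounded and exterior $C^1$ domains in every dimension. In dimensions two and three it holds in all bounded, exterior and graph Lipschitz domains. We also show that $BMO^{-1}(\Omega)$ is exactly the space of data whose Stokes flow has finite Koch–Tataru norm.

## 1. Introduction

We consider
$$
\partial_tu-\Delta u+\operatorname{div}(u\otimes u)+\nabla p=0,\quad \operatorname{div}u=0\ \text{ in }\Omega,\qquad u|_{\partial\Omega}=0,\qquad u(0)=a .
$$

### Known results

For $\Omega=\mathbb R^n$, Koch and Tataru [KT] proved global well-posedness for small $a\in BMO^{-1}$. Uniqueness fails for large data on the torus [CP]. Auscher and Frey [AF] gave a second proof of the Koch–Tataru theorem and pointed to rough domains as a possible extension. To my knowledge, the theorem has not been proved in any domain with a no-slip boundary, including the half-space.

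The best critical small-data results that I know with a boundary are the following.

- **Half-space and smooth domains:** $L^{n,\infty}$ [KY], and Besov spaces of regularity $-1+n/p$ with $p<\infty$ [Am, CPS, CJ1]. Global solvability in homogeneous Besov spaces on exterior domains is recent [CJ2].
- **Three-dimensional Lipschitz domains:** $L^3$, by Tolksdorf [To] for bounded domains and by Tolksdorf and Watanabe [TW] for exterior domains.

Let $A$ be the Stokes operator and $\mathbb P$ the Helmholtz projection on $L^2(\Omega)$. A basic ingredient in the whole space is the estimate
$$\|e^{-tA}\mathbb P\operatorname{div}F\|_\infty\le Ct^{-1/2}\|F\|_\infty .$$
It is known in the half-space [BJ, KLLT]. For smooth bounded and exterior domains, Abe [Ab] proved a finite-time version with a loss of regularity. For bounded $C^{1,\alpha}$ domains, see also the $L^1$ smoothing estimates of Breit and Gaudin recalled in [BG]. The $L^\infty$ resolvent estimates in nonsmooth domains [GS, Sh2] concern solenoidal data.

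### Results

Throughout, $\Omega\subset\mathbb R^n$ is one of the following:

- for $n=2,3$: a bounded Lipschitz domain, an exterior Lipschitz domain, or the region above a Lipschitz graph;
- for $n\ge4$: a bounded $C^1$ domain, an exterior $C^1$ domain, or the half-space.

No smallness of the Lipschitz constant is assumed. Functions on $\Omega$ are extended by zero, and $d(x)=\operatorname{dist}(x,\partial\Omega)$.

Let $\mathcal V$ be the space of divergence-free fields in $C_c^\infty(\Omega)$. We define $BMO^{-1}(\Omega)$ as the space of functionals $a=\operatorname{div}F$ on $\mathcal V$,
$$\langle a,\zeta\rangle=-\int F:\nabla\zeta,\qquad F\in BMO(\mathbb R^n;\mathbb R^{n\times n}),$$
with norm $\|a\|=\inf\|F\|_{BMO}$. Thus it consists of all restrictions to $\Omega$ of Koch–Tataru data, modulo gradients. It contains $L^{n,\infty}(\Omega)$ and the restrictions of $\dot B^{-1+n/p}_{p,\infty}(\mathbb R^n)$ for $p<\infty$. In the half-space it contains $e_1/x_n$. We write $a\in VMO^{-1}(\Omega)$ if $F$ can be chosen in the $BMO$ closure of the bounded Lipschitz functions.

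For $0<T\le\infty$, the Koch–Tataru norm is
$$
\|u\|_{X_T}=\sup_{0<t<T}t^{1/2}\|u(t)\|_\infty+\sup_{x\in\mathbb R^n,\ R^2<T}\Big(R^{-n}\int_0^{R^2}\!\!\int_{B_R(x)}|u|^2\Big)^{1/2}.
$$

**Theorem 1.** The operator $e^{-tA}\mathbb P\operatorname{div}$ has a kernel $K_t(x,y)$. For $F\in BMO$, the integral $\mathcal K_tF=\int_\Omega K_t(\cdot,y)F(y)\,dy$ converges absolutely and depends only on $a=\operatorname{div}F\in BMO^{-1}(\Omega)$. Write
$$S(t)a=\mathcal K_tF,\qquad \mathcal IG(t)=\int_0^t\mathcal K_{t-s}G(s)\,ds .$$
Then, with constants depending only on $\Omega$:

1. $\|\mathcal K_tF\|_\infty\le Ct^{-1/2}\|F\|_{BMO}$ for all $t>0$;
2. $C^{-1}\|a\|\le\|S(\cdot)a\|_{X_\infty}\le C\|a\|$;
3. $\|\mathcal I(u\otimes v)\|_{X_T}\le C\|u\|_{X_T}\|v\|_{X_T}$ for $0<T\le\infty$.

A *mild solution* is a field $u\in X_T$ with $u=S(\cdot)a-\mathcal I(u\otimes u)$. A *test field* is a divergence-free field $Z$, smooth in $x$ and $C^1$ in $t$, with compact support in $\Omega\times[0,T)$. Let $r_0$ be the size of the boundary charts, with $r_0=\infty$ for a graph domain, and put
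$$\vartheta(x,s)=\min\Big\{1,\frac{d(x)}{\min(s,r_0)}\Big\}.$$

**Theorem 2.** There are $\eta,\eta_1,\varepsilon,C>0$, depending only on $\Omega$, with the following properties.

1. If $\|a\|\le\eta$, there is a global mild solution with $\|u\|_{X_\infty}\le C\|a\|$. It depends Lipschitz continuously on $a$.
2. If $a\in VMO^{-1}(\Omega)$ has any size, there is a mild solution for some $T>0$.
3. In both cases $u$ is the unique mild solution with $\lim_{\tau\to0}\|u\|_{X_\tau}\le\eta_1$.
4. Every mild solution is divergence free and satisfies, for every test field,
$$\iint u\cdot(\partial_tZ+\Delta Z)+(u\otimes u):\nabla Z=-\langle a,Z(0)\rangle. \tag{1.1}$$
It obeys the no-slip condition in the form
$$|u(x,t)|\le C\big(\|a\|+\|u\|_{X_T}^2\big)\,t^{-1/2}\,\vartheta(x,\sqrt t)^\varepsilon\quad\text{a.e.}$$

### The idea

One motivation is the work of Kang and Min [KM] on separation points. They compute exactly the wall shear of the half-space Stokes flow driven by localized boundary data. For normal data, its leading term far from the source is the half time-derivative of the slip velocity of a potential flow.

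This illustrates the difficulty. At the wall, a normal derivative costs $t^{-1/2}$ and gives no spatial decay. One therefore cannot expect the Oseen bound $|K_t|\lesssim(|x-y|+\sqrt t)^{-n-1}$ used in [KT]; compare [KLLT].

The remedy is as follows. The bad part of the gradient should lie in a layer of thickness $\sqrt t$ and be controlled by the potential flow outside that layer. Explicit formulas are unavailable in our domains, so we prove this as a pair of inequalities, Lemmas 4 and 5. There the half derivative appears as $|\lambda|^{1/2}$, where $\lambda$ is the Laplace variable. The smallness of the boundary-generated vorticity outside the layer is used again in Lemma 10.

We also use Shen's boundary estimates [Sh1], iterations of Campanato and Avellaneda–Lin type, the time splitting of [KT], and Carleson duality as in [AF].

## 2. Notation and quoted results

Let $V=\{u\in H^1_0(\Omega):\operatorname{div}u=0\}$. In our domains $\mathcal V$ is dense in $V$. We have $D(A^{1/2})=V$ and $\|A^{1/2}u\|_2=\|\nabla u\|_2$.

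Throughout, $\lambda\ne0$, $|\arg\lambda|<7\pi/8$, and
$$\ell=|\lambda|^{-1/2},\qquad \mathcal R_\lambda=(\lambda+A)^{-1}\mathbb P .$$
Constants depend only on $\Omega$ unless indicated. The energy estimate and the inequality $\|u\|^2_{2n/(n-1)}\le C\|u\|_2\|\nabla u\|_2$ give
$$
\|\mathcal R_\lambda f\|_2\le C\ell^2\|f\|_2,\qquad \|\mathcal R_\lambda\operatorname{div}F\|_{2n/(n-1)}\le C\ell^{1/2}\|F\|_2. \tag{2.1}
$$

A *$\lambda$-solution* in an open set $U\subset\mathbb R^n$ is a divergence-free field $u\in H^1_{loc}(U)$, vanishing outside $\Omega$, such that
$$\int\lambda u\cdot\zeta+\nabla u:\nabla\zeta=0$$
for all $\zeta\in V$ with compact support in $U$. Thus $\lambda u-\Delta u+\nabla p=0$ in $U\cap\Omega$.

Near a boundary point, taken as origin, $\Omega=\{y_n>\psi(y')\}$ with $\|\nabla\psi\|_\infty\le M$. Put
$$D_r=\{|y'|<r,\ \psi(y')<y_n<10(M+1)r\},\qquad \delta(y)=y_n-\psi(y').$$
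We choose $r_0$ so that this description holds, with $\delta\simeq d$, for $r\le 10r_0$. For all $h,r>0$,
$$
|\Omega\cap B_r(x)\cap\{d<h\}|\le Ch\,b^{n-1},\qquad b=\min(r,r_0+h). \tag{2.2}
$$

We use two published results on the Stokes system.

**(S)** *Let $D$ be a bounded Lipschitz domain with connected boundary and $\operatorname{diam}D\ge\ell$. If $u\in H^1(D)$ solves $\lambda u-\Delta u+\nabla p=0$ and $\operatorname{div}u=0$, then its nontangential maximal function satisfies*
$$\|u^*\|_{L^2(\partial D)}\le C\|u\|_{L^2(\partial D)}.$$
*The constant depends only on $n$ and the Lipschitz character of $D$.*

This is [Sh1, §5] for $n\ge3$ and [GT, §2] for $n=2$.

**(W)** *There is $q>n$ with the following property. If $r\le r_0$ and $u\in H^1(D_{2r})$ solves the homogeneous stationary Stokes system and vanishes on the graph, then*
$$\big(\operatorname{avg}_{D_r}|\nabla u|^q\big)^{1/q}\le C\big(\operatorname{avg}_{D_{2r}}|\nabla u|^2\big)^{1/2}.$$

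This is the local form of the $W^{1,q}$ estimate. See [BS, MW] for Lipschitz domains with $n\le3$, and [GSS] for $C^1$ domains; see also [Sh2, §2]. Our restriction to $C^1$ boundaries for $n\ge4$ is needed only here.

We also use standard facts on the Bogovskiĭ operator and Nečas's pressure inequality [Ga], and on $BMO$, Carleson measures and the Hardy space $\mathcal H^1$ [St].

## 3. Local estimates

**Lemma 3.** Let $u$ be a $\lambda$-solution in $B_{2r}(x)$.

(a) If $B_r(x)\subset\Omega$, then $|\nabla^ju(x)|\le C_jr^{-j}\operatorname{avg}_{B_r(x)}|u|$.

(b) In general, $\|\nabla u\|_{L^2(B_r(x))}\le C(r^{-1}+\ell^{-1})\|u\|_{L^2(B_{2r}(x))}$.

*Proof.* (a) Scale to $r=1$. The pressure is harmonic, so $w=\Delta u$ solves $(\lambda-\Delta)w=0$. For a cutoff $\chi$,
$$(\lambda+1-\Delta)(\chi w)=(\chi-\Delta\chi)w-2\nabla\chi\cdot\nabla w .$$
Since $|\lambda+1+|\xi|^2|\ge c(1+|\xi|^2)$, this gains one local derivative uniformly in $\lambda$. Iterating from a negative Sobolev space bounds every local Sobolev norm of $w$ by $\|u\|_{L^1(B_1)}$. Interior regularity for $\Delta u=w$ gives (a).

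(b) By covering, we may assume $r\le\ell$. By (a) and another covering, it suffices to treat boundary cylinders and large balls containing all of $\partial\Omega$.

For cylinders, let $r\le s<s'\le2r$. Nečas's inequality gives, after normalizing $p$,
$$\|p\|_{L^2(D_{s'})}\le C\|\nabla u\|_{L^2(D_{s'})}+Cr^{-1}\|u\|_{L^2(D_{2r})}.$$
Testing the equation with $\chi^2\bar u$ yields
$$\|\nabla u\|^2_{L^2(D_s)}\le\tfrac12\|\nabla u\|^2_{L^2(D_{s'})}+C(s'-s)^{-2}\|u\|^2_{L^2(D_{2r})}.$$
The usual iteration absorbs the first term.

For a large ball, use the same test function with $\nabla\chi$ supported in an annulus at distance $\simeq r$ from $\partial\Omega$. There (a) bounds $\nabla u$ and $\nabla p=\Delta u-\lambda u$ directly. ∎

The velocity cannot concentrate in the boundary layer. Indeed, let $\ell\le h\le r\le r_0$, and let $u$ be a $\lambda$-solution near $\overline{D_{3r}}$. Following [Sh1], apply (S) in $D_s$ for $2r<s<3r$:
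$$\int_{D_r\cap\{\delta<h\}}|u|^2\le Ch\int_{\partial D_s}|u^*|^2\le Ch\int_{\Omega\cap\partial D_s}|u|^2 .$$
Averaging in $s$ gives
$$
\int_{D_r\cap\{\delta<h\}}|u|^2\le C\,\frac hr\int_{D_{3r}}|u|^2. \tag{3.1}
$$

The next lemma shows that in $L^1$, up to a logarithm, a derivative still gains a full power of $r$.

**Lemma 4.** If $r\ge\ell$ and $u$ is a $\lambda$-solution in $B_{4r}(x)$, then
$$
\int_{\Omega\cap B_r(x)}|\nabla u|\,(1+\ell/d)^{1/4}\le Cr^{n/2-1}\log(2+r/\ell)\,\|u\|_{L^2(B_{4r}(x))}.
$$

*Proof.* Normalize the last norm to $1$. Let $E_h=\Omega\cap B_{2r}(x)\cap\{d<h\}$ and $b=\min(r,r_0+h)$.

For $h\ge\ell$ we have $\int_{E_h}|u|^2\le Ch/b$. This is trivial if $h\ge c\min(r,r_0)$. Otherwise it follows from (3.1), by covering with cylinders of size comparable to $\min(r,r_0)$. With (2.2), we obtain
$$
|E_h|^{1/2}\|u\|_{L^2(E_h)}\le Ch\,b^{n/2-1}\le Ch\,r^{n/2-1}. \tag{3.2}
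$$

On $B_r(x)\cap\{d<\ell\}$, Lemma 3(b) on balls of radius $\ell/2$ bounds the $L^2$ norm of $\nabla u$ by $C\ell^{-1}\|u\|_{L^2(E_{2\ell})}$. By (2.2), the $L^2$ norm of $(\ell/d)^{1/4}$ there is at most $C(\ell b^{n-1})^{1/2}$, with $b$ evaluated at $h=\ell$. So this layer contributes at most $Cr^{n/2-1}$.

On $B_r(x)\cap\{h\le d<2h\}$ with $\ell\le h\le r$, Lemma 3(a) bounds the $L^2$ norm of $\nabla u$ by $Ch^{-1}\|u\|_{L^2(E_{3h})}$. By (3.2), each of these $O(\log(2+r/\ell))$ dyadic layers contributes at most $Cr^{n/2-1}$. So does the region $d\ge r$, again by Lemma 3(a). ∎

**Lemma 5.** There is $\alpha\in(0,1)$ such that, for $x\in\Omega$, $r>0$ and every $\lambda$-solution $u$ in $B_r(x)$,
$$
|u(x)|\le C\,\vartheta\big(x,\min(r,\ell)\big)^\alpha\,(1+r/\ell)^{1-\alpha}\,r^{-n/2}\|u\|_{L^2(B_r(x))}.
$$

*Proof.* If $d(x)\ge r/8$, use Lemma 3(a). Otherwise take a nearest boundary point as origin and put $N(\rho)=\rho^{-n/2}\|u\|_{L^2(B_\rho)}$. Then $|u(x)|\le CN(2d(x))$ and $B_{r/2}\subset B_r(x)$. The lemma follows by combining three estimates, valid for $\sigma\le\rho\le r/2$:
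$$
N(\sigma)\le C\,N(\rho)\times
\begin{cases}
(\sigma/\rho)^\alpha,&\rho\le\min(\ell,r_0),\\
(\rho/\sigma)^{1-\alpha},&\ell\le\sigma\le\rho\le r_0,\\
1,&r_0\le\sigma .
\end{cases}
$$

*Step 1: scales below $\ell$.* Let $w\in H^1_0(D_\rho)$ be the divergence-free solution of $-\Delta w+\nabla\pi=-\lambda u$. Poincaré's inequality gives
$$\|\nabla w\|_2\le C(\rho/\ell)^2\|\nabla u\|_{L^2(D_\rho)}.$$
Apply (W) and Hölder's inequality to $u-w$. For $0<\theta<1$,
$$\|\nabla u\|_{L^2(D_{\theta\rho})}\le C\big[\theta^{n/2-n/q}+(\rho/\ell)^2\big]\|\nabla u\|_{L^2(D_\rho)}.$$
Let $\alpha<1-n/q$. Choose $\theta$ small and then $c$ small. For $\rho\le c\ell$, the factor on the right is at most $\theta^{n/2-1+\alpha}$. Iterate, using Poincaré's inequality at scale $\sigma$ and Lemma 3(b) at the initial scale. This proves the first estimate.

*Step 2: scales between $\ell$ and $r_0$.* We compare $u$ with a potential flow. Suppose that $u$ is a $\lambda$-solution near $\overline{D_{3\rho}}$, that $\rho\ge4\ell$, and that $\|u\|_{L^2(D_{3\rho})}=1$. Put $h=\sqrt{\ell\rho}$ and $\phi=-p/\lambda$. Since $u-\nabla\phi=\lambda^{-1}\Delta u$, Lemma 3(a) gives
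$$\|u-\nabla\phi\|_{L^2(D_\rho\cap\{\delta>h\})}\le C\ell^2/h^2=C\ell/\rho .$$
Redefine $\phi$ on $\{\delta<h\}$ by the bi-Lipschitz reflection $\delta\mapsto2h-\delta$. The new function belongs to $H^1(D_\rho)$. By (3.1),
$$\|u-\nabla\phi\|_{L^2(D_\rho)}\le C\ell/\rho+C\|u\|_{L^2(D_\rho\cap\{\delta<2h\})}\le C(\ell/\rho)^{1/4}.$$

Let $\nabla\phi_0$ be the orthogonal projection of $u$ onto $\nabla H^1(D_\rho)$. It satisfies the same error bound, and $\|\nabla\phi_0\|_2\le1$. For $\chi\in C_c^\infty(B_\rho)$,
$$\int_{D_\rho}\nabla\phi_0\cdot\nabla\chi=\int u\cdot\nabla\chi=0 .$$
So $\phi_0$ is harmonic with zero Neumann data on $B_\rho\cap\partial\Omega$. Flatten the boundary and reflect evenly. The De Giorgi–Nash theorem and Caccioppoli's inequality give $\alpha_0>0$ with
$$\|\nabla\phi_0\|_{L^2(D_{\theta\rho})}\le C\theta^{n/2-1+\alpha_0}.$$
Hence
$$\|u\|_{L^2(D_{\theta\rho})}\le C\big[\theta^{n/2-1+\alpha_0}+(\ell/\rho)^{1/4}\big]\|u\|_{L^2(D_{3\rho})}.$$
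Let $\alpha<\alpha_0$, fix $\theta$ small, and iterate while $\rho/\ell$ exceeds a large constant. This proves the second estimate.

*Step 3: scales above $r_0$.* If $\Omega$ is bounded and $\rho>\operatorname{diam}\Omega$, then $u=0$. If $\rho\le\operatorname{diam}\Omega$, the ratio $\rho/\sigma$ is bounded. So let $\Omega$ be exterior, scaled so that $\mathbb R^n\setminus\Omega\subset B_1$. We may assume $1\le\sigma\le\rho/100$ and $N(\rho)=1$.

Let $W$ be the space of divergence-free fields in $H^1_0(B_{\rho/2})$. Put $m=\min(\rho,\ell)$ and, on $B_{\rho/2}$,
$$[w]=m^{-1}\|w\|_2+\|\nabla w\|_2,\qquad \mathfrak a(w,\zeta)=\int\lambda w\cdot\bar\zeta+\nabla w:\nabla\bar\zeta .$$
The form $\mathfrak a$ is bounded for $[\cdot]$, and $|\mathfrak a(w,w)|\ge c[w]^2$ on $W$. Choose $w\in W$ so that $U=u+w$ satisfies $\mathfrak a(U,\zeta)=0$ for all $\zeta\in W$. Thus $U$ solves the system without the obstacle.

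Lemma 3(b) gives $\|U\|_2\le Cm[u]\le C\rho^{n/2}$. The interior estimate then gives $|U|+\rho|\nabla U|\le C$ on $B_{\rho/4}$. Define the antisymmetric matrix
$$
\Psi[U]_{ij}(y)=\int_0^1s^{n-2}\big(y_jU_i(sy)-y_iU_j(sy)\big)\,ds. \tag{3.3}
$$
Then $\operatorname{div}\Psi=U$, $|\Psi|\le C|y|$ and $|\nabla\Psi|\le C$ on $B_{\rho/4}$.

Let $\chi\in C_c^\infty(B_{\rho/4})$ equal $1$ on $B_1$, and put $\xi=\operatorname{div}(\chi\Psi)=\chi U+\Psi\nabla\chi$. Then $w-\xi\in W$ vanishes outside $\Omega$. It is a valid test function for both $u$ and $U$, so $\mathfrak a(w,w-\xi)=0$. Therefore $[w]\le C[\xi]$.

A fixed $\chi$ supported in $B_2$ gives $[w]\le C(1+1/m)$. If $m\le100$, this yields $\|w\|_2\le C$. If $m>100$ and $n\ge3$, it yields $\|w\|_{2n/(n-2)}\le C$.

If $m>100$ and $n=2$, take $\chi=\chi_0(\log|y|/\log m)$, where $\chi_0=1$ on $(-\infty,0]$ and $\chi_0=0$ on $[1/2,\infty)$. Then $\xi$ is supported in $\overline{B_{\sqrt m}}$, and
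$$|\xi|\le C,\qquad|\nabla\xi|\le \frac C\rho+\frac{C\,\mathbf 1_{|y|>1}}{|y|\log m}.$$
Hence $[w]\le C(\log m)^{-1/2}$. Split $w$ at frequency $1$. By Cauchy–Schwarz, the low-frequency part is bounded by $C(\log m)^{1/2}[w]\le C$. The high-frequency part has $L^2$ norm at most $[w]$.

In every case $\sigma^{-n/2}\|w\|_{L^2(B_\sigma)}\le C$, so $N(\sigma)\le C$. ∎

## 4. The kernel

Fix $\varepsilon=\alpha/8$. For $x,y\in\Omega$ with $x\neq y$, put
$$d_x(y)=\min(d(y),|x-y|),\qquad \omega_\ell(x,y)=\Big(1+\frac{\ell}{d_x(y)}\Big)^{\varepsilon}\Big(1+\frac{|x-y|}{\ell}\Big)^{2\varepsilon}.$$
For $s\le s'$,
$$
\vartheta(x,s)\le(s'/s)\,\vartheta(x,s'),\qquad\omega_{s'}\le(s'/s)^\varepsilon\omega_s. \tag{4.1}
$$

**Proposition 6.** On bounded, compactly supported matrix fields, $\mathcal R_\lambda\operatorname{div}$ has a kernel $k_\lambda(x,y)$. It is jointly measurable and holomorphic in $\lambda$, and
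$$
\int_\Omega|k_\lambda(x,y)|\,\omega_\ell(x,y)\,dy\le C\ell\,\vartheta(x,\ell)^\varepsilon, \tag{4.2}
$$
$$
|k_\lambda(x,y)|\le C\operatorname{avg}_{B(y,\,d_x(y)/4)}|k_\lambda(x,\cdot)|. \tag{4.3}
$$

*Proof.* Fix $x\in\Omega$ and a unit vector $e$. Let $v^\sigma=\mathcal R_\lambda(|B_\sigma|^{-1}\mathbf 1_{B_\sigma(x)}e)$. By symmetry of the resolvent,
$$\int v^\sigma\cdot f=\operatorname{avg}_{B_\sigma(x)}e\cdot\mathcal R_\lambda f,\qquad -\int\nabla v^\sigma:F=\operatorname{avg}_{B_\sigma(x)}e\cdot\mathcal R_\lambda\operatorname{div}F .$$
If $f,F\in L^2$ vanish in $B_r(x)$, then $\mathcal R_\lambda f$ and $\mathcal R_\lambda\operatorname{div}F$ are $\lambda$-solutions there. So the right sides converge as $\sigma\to0$. Thus $v^\sigma$ converges weakly in $H^1$ outside each ball about $x$, and the limit $v$ is a $\lambda$-solution in $\mathbb R^n\setminus\{x\}$.

Lemma 5, (2.1) and duality give
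$$
\|v\|_{L^2(\Omega\setminus B_r(x))}\le C\vartheta(x,\ell)^\alpha\,\ell^2(r/\ell)^{1-\alpha}r^{-n/2}\qquad(r\ge\ell), \tag{4.4}
$$
$$
\|\nabla v\|_{L^2(\Omega\setminus B_r(x))}\le C\vartheta(x,r)^\alpha\,\ell^{1/2}r^{(1-n)/2}\qquad(r\le8\ell). \tag{4.5}
$$

Define $e\cdot k_\lambda(x,y)F=-\nabla v(y):F$. By Lemmas 3(a) and 5, $\nabla v^\sigma(y)\to\nabla v(y)$ for $y\ne x$, with bounds locally uniform in $\lambda$. This gives measurability and holomorphy. Lemma 3(a), applied to the derivatives of $v$, gives (4.3).

To prove (4.2), consider the dyadic annuli $r\le|x-y|<2r$. If $r\le8\ell$, then by (2.2) the weight has $L^2$ norm at most $C(\ell/r)^\varepsilon r^{n/2}$ on the annulus. By (4.5) and (4.1), the annulus contributes at most
$$C\ell\,\vartheta(x,\ell)^\varepsilon(r/\ell)^{1/2-2\varepsilon}.$$
If $r>8\ell$, cover the annulus by boundedly many balls of radius $r/8$ centered in it. By Lemma 4 and (4.4), it contributes at most
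$$C\ell\,\vartheta(x,\ell)^\varepsilon(r/\ell)^{2\varepsilon-\alpha}\log(r/\ell).$$
Both series converge, which proves (4.2).

Finally, let $|F|\le1$ have compact support, and put $E=\mathcal R_\lambda\operatorname{div}F-\int k_\lambda(\cdot,y)F(y)\,dy$. Let $B\subset\Omega$ be a ball of radius $r\le\ell$. By construction, the part of $F$ outside $2B$ contributes nothing to $E$ on $B$. For the part inside $2B$, (2.1) and (4.5) give $\operatorname{avg}_B|E|\le C(r\ell)^{1/2}$. Lebesgue differentiation gives $E=0$ a.e. ∎

Let $\Gamma_t$ be the upward-oriented boundary of $\{|\lambda|>1/t,\ |\arg\lambda|<3\pi/4\}$. Then
$$K_\tau(x,y)=\frac1{2\pi i}\int_{\Gamma_t}e^{\lambda\tau}k_\lambda(x,y)\,d\lambda$$
is independent of $t$ and is the kernel of $e^{-\tau A}\mathbb P\operatorname{div}$. By truncation, both kernel representations hold for every $F\in L^2$ for which the integrals converge absolutely. Put $K_t^*=\sup_{t/2\le\tau\le t}|K_\tau|$.

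The next estimate replaces the Oseen bound.

**Proposition 7.** Fix $x\in\Omega$, $t>0$ and $R\ge0$. Let $g\ge0$ vanish on $B_R(x)$, and suppose that
$$
\operatorname{avg}_{B_\sigma(y)}g\le\Big(1+\frac{\sqrt t}\sigma\Big)^\varepsilon\Big(1+\frac{|x-y|}{\sqrt t}\Big)^\varepsilon\quad\text{whenever }0<\sigma\le\frac{|x-y|}2. \tag{$*$}
$$
Then
$$
\int_\Omega K_t^*(x,y)g(y)\,dy\le C\,\Theta(x,t,R),\qquad \Theta(x,t,R):=t^{-1/2}\Big(1+\frac R{\sqrt t}\Big)^{-\varepsilon}\vartheta(x,\sqrt t)^\varepsilon .
$$

*Proof.* Put $\tilde g(y)=\operatorname{avg}_{B(y,d_x(y)/2)}g$. Since $d_x$ is $1$-Lipschitz, (4.3) and Fubini's theorem give $\int|k_\lambda|g\le C\int|k_\lambda|\tilde g$.

The function $\tilde g$ vanishes on $B_{R/2}(x)$. So $(*)$ gives $\tilde g\le C(1+R/\sqrt t)^{-\varepsilon}\omega_{\sqrt t}$.

On $\Gamma_t$ we have $\ell\le\sqrt t$, and $|e^{\lambda\tau}|\le Ce^{-t|\lambda|/4}$ for $t/2\le\tau\le t$. By (4.1) and (4.2),
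$$\int K^*_tg\le C\Big(1+\frac R{\sqrt t}\Big)^{-\varepsilon}\vartheta(x,\sqrt t)^\varepsilon\int_{\Gamma_t}e^{-t|\lambda|/4}(t|\lambda|)^\varepsilon|\lambda|^{-1/2}\,|d\lambda| .$$
The last integral is a constant times $t^{-1/2}$. ∎

Suppose that $\|F\|_{BMO}\le1$, and write $F_B$ for its mean on $B$. If balls $B,B'$ of radii $s,s'$ lie in a ball of radius $L$, then
$$
\operatorname{avg}_{B'}|F-F_B|\le C\big(1+\log(L/s)+\log(L/s')\big). \tag{4.6}
$$
In particular, $|F-F_{B_{\sqrt t}(x)}|$ satisfies $(*)$ up to a constant. So do constant functions. Hence $\int k_\lambda F$ and $\int K_tF$ converge absolutely.

**Lemma 8.** If $F\in BMO$ and $\int F:\nabla\zeta=0$ for all $\zeta\in\mathcal V$, then $\mathcal K_tF=0$ a.e. In particular, $\mathcal K_t$ annihilates constants.

*Proof.* If $\Omega$ is bounded, this follows from the density of $\mathcal V$ in $V$. Otherwise, write $\operatorname{div}F=\nabla\pi$ with $\pi\in L^2_{loc}(\overline\Omega)$.

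For large $r$, let $U_r=D_{2r}$ in a graph domain and $U_r=B_{2r}\setminus\overline{B_r}$ in an exterior domain. By Nečas's inequality we can normalize $\pi$ so that
$$\|\pi\|_{L^2(U_r)}\le C\|F\|_{L^2(U_r)}\le C_F\,r^{n/2}\log r .$$
Take $\chi\in C_c^\infty(B_{2r})$ with $0\le\chi\le1$, $\chi=1$ on $B_r$ and $|\nabla\chi|\le C/r$. Then $\operatorname{div}(\chi F)=\nabla(\chi\pi)+f$, where $f=(F-\pi I)\nabla\chi$ vanishes on $B_r$. By Lemma 5 and (2.1), for $x\in B_{r/2}$,
$$|\mathcal R_\lambda\operatorname{div}(\chi F)(x)|=|\mathcal R_\lambda f(x)|\le C_\lambda r^{1-\alpha-n/2}\|f\|_2\le C_{\lambda,F}\,r^{-\alpha}\log r .$$
Let $r\to\infty$ along integers. Dominated convergence gives $\int k_\lambda F=0$ a.e. Now integrate over $\Gamma_t$. ∎

## 5. The Koch–Tataru estimates

### The linear flow

Let $\|F\|_{BMO}\le1$. Lemma 8 and Proposition 7, applied to $|F-F_{B_{\sqrt t}(x)}|$, give
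$$
|\mathcal K_tF(x)|\le C\,\Theta(x,t,0). \tag{5.1}
$$
This proves Theorem 1(1).

For the Carleson bound, let $B=B_{2R}(x_0)$. Split $F-F_B=F_1+F_2$, where $F_1=(F-F_B)\mathbf 1_B$. The operator $A^{-1/2}\mathbb P\operatorname{div}$ is a contraction on $L^2$. So the spectral theorem and the John–Nirenberg inequality give
$$\int_0^\infty\|\mathcal K_tF_1\|_2^2\,dt\le\tfrac12\|F_1\|_2^2\le CR^n .$$

Let $x\in B_R(x_0)$ and $t\le R^2$. Then $F_2$ vanishes on $B_R(x)$, and its averages in $(*)$ vanish unless $|x-y|\ge R/2$. For such $y$, (4.6) with $L=6|x-y|$ verifies $(*)$ up to a constant. Hence
$$|\mathcal K_tF_2(x)|\le Ct^{-1/2}(\sqrt t/R)^\varepsilon .$$
The square of this has integral at most $C$ over $(0,R^2)$. This proves the upper bound in Theorem 1(2). The lower bound is proved in Section 6.

### The Duhamel term

It suffices to bound $\mathcal IG$ in $X_T$ when
$$
|G(y,s)|\le\frac1s,\qquad\int_0^{r^2}\!\!\int_{B_r(y)}|G|\le r^n\qquad(s<T,\ r^2<T). \tag{5.2}
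$$

**Lemma 9.** Suppose that (5.2) holds and that $G$ vanishes on $B_R(x)\times(0,t)$, where $R\ge0$ and $t<T$. Then
$$\int_0^t\!\!\int_\Omega|K_{t-s}(x,y)||G(y,s)|\,dy\,ds\le C\,\Theta(x,t,R).$$

*Proof.* For $s>t/2$, apply Proposition 7 at time $t-s$ to the indicator of the complement of $B_R(x)$. By (4.1),
$$\Theta(x,t-s,R)\le\big(t/(t-s)\big)^{(1+\varepsilon)/2}\,\Theta(x,t,R).$$
Multiply by $2/t$ and integrate over $(t/2,t)$.

The part $s<t/2$ is at most $\int K_t^*g$, where $g=\int_0^{t/2}|G(s)|\,ds$. For $\sigma\le\sqrt t$, splitting at $s=\sigma^2$ gives
$$\operatorname{avg}_{B_\sigma(y)}g\le C+\log(t/\sigma^2).$$
For $\sigma>\sqrt t$ the average is at most $C$, by covering. So $g$ satisfies $(*)$ up to a constant, and Proposition 7 applies. ∎

Taking $R=0$ gives the $L^\infty$ part of the $X_T$ bound. For the Carleson part on $B_R(x_0)\times(0,R^2)$, Lemma 9 handles the part of $G$ outside $B_{2R}(x_0)$ exactly as for $F_2$. The next lemma handles the rest and completes the proof of Theorem 1(3).

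**Lemma 10.** If $G$ satisfies (5.2) and is supported in $B_{2R}(x_0)\times(0,R^2)$ with $R^2<T$, then $\|\mathcal IG\|_{L^2(\Omega\times(0,\infty))}\le CR^{n/2}$.

*Proof.* By truncation, Lemma 9 and Fatou's lemma, we may assume that $G$ is bounded. Note that $\iint|G|\le CR^n$.

Take $g\in C_c^\infty(\Omega\times(0,\infty))$ with $L^2$ norm $1$, and put
$$z(s)=\int_s^\infty e^{-(t-s)A}\mathbb Pg(t)\,dt,\qquad z_0=z(0).$$
Then $\iint\mathcal IG\cdot g=-\iint G:\nabla z$. Squaring $-z'+Az=\mathbb Pg$ and integrating gives
$$\|\nabla z_0\|_2^2+\int_0^\infty\big(\|z'\|_2^2+\|Az\|_2^2\big)ds\le1 .$$
With $e^{s\Delta}$ the heat semigroup on $\mathbb R^n$, write $z=w_1+w_2+w_3$, where
$$w_1=z-e^{-sA}z_0,\qquad w_2=e^{-sA}z_0-e^{s\Delta}z_0,\qquad w_3=e^{s\Delta}z_0 .$$
We show that $\iint|G||\nabla w_i|\le CR^{n/2}$ for each $i$.

*The term $w_1$.* Put $f=z'+Az$. Then $w_1(s)=\int_0^se^{-(s-\tau)A}f(\tau)\,d\tau$, so
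$$s^{-1/2}\|\nabla w_1(s)\|_2\le\int_0^1(1-\theta)^{-1/2}\|f(\theta s)\|_2\,d\theta .$$
Minkowski's inequality gives $\int_0^\infty\|\nabla w_1\|_2^2\,ds/s\le C$. Since $\iint s|G|^2\le\iint|G|\le CR^n$, Cauchy–Schwarz gives the claim.

*The term $w_3$.* The measure $|G|\,dy\,ds$ is a parabolic Carleson measure of norm at most $C$. Carleson's embedding theorem gives $\iint|e^{s\Delta}\nabla z_0|^2|G|\le C$. Now apply Cauchy–Schwarz.

*The term $w_2$.* This is the flow created by the wall. The spectral theorem gives
$$\|w_2(s)\|_2\le2\sqrt s,\qquad\|\nabla w_2(s)\|_2\le2,\qquad\|\nabla w_2(s)\|_2\to0\ \text{ as }s\to0 .$$
Its vorticity $\varpi=\operatorname{curl}w_2$ solves the heat equation in $\Omega$ with zero initial value.

Fix $s<R^2$ and put $h=s^{1/4}R^{1/2}\le R$. Take a Lipschitz cutoff $\chi$, compactly supported in $\Omega$, with $\chi=1$ on $\Omega\cap B_{2R}(x_0)\cap\{d\ge h\}$ and $|\nabla\chi|\le C/h$. Then
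$$\frac d{d\tau}\|\chi\varpi(\tau)\|_2^2\le2\int|\nabla\chi|^2|\varpi(\tau)|^2\le Ch^{-2},$$
so $\|\chi\varpi(s)\|_2\le C\sqrt s/h$. Since $\operatorname{div}w_2=0$,
$$\|\nabla(\chi w_2(s))\|_2\le C\|\operatorname{curl}(\chi w_2(s))\|_2+\|\operatorname{div}(\chi w_2(s))\|_2\le C\sqrt s/h .$$
On $\{d<h\}$ we use (2.2) and $\|\nabla w_2\|_2\le2$. Altogether,
$$\int_{\Omega\cap B_{2R}(x_0)}|\nabla w_2(s)|\le CR^{n/2}\Big[\frac{\sqrt s}h+\Big(\frac hR\Big)^{1/2}\Big]\le CR^{n/2}\Big(\frac s{R^2}\Big)^{1/8}.$$
Use $|G|\le1/s$ and integrate over $(0,R^2)$. ∎

### Proof of Theorem 2

Let $C_0$ and $C_1$ be the constants in the upper bound of Theorem 1(2) and in Theorem 1(3). Put $\eta_1=1/(4C_1)$.

*Existence.* If $\|Sa\|_{X_T}\le\eta_1/2$, the map $u\mapsto Sa-\mathcal I(u\otimes u)$ is a contraction, with constant $1/2$, on the closed ball of radius $\eta_1$ in $X_T$. Its fixed point has norm at most $2\|Sa\|_{X_T}$ and depends Lipschitz continuously on $Sa$. This proves (1) with $\eta=\eta_1/(2C_0)$.

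If $F$ is bounded and Lipschitz, then $|F(y)-F(x)|\le C_F|x-y|^\varepsilon$. Lemma 8 and Proposition 7 give $\|\mathcal K_tF\|_\infty\le C_Ft^{(\varepsilon-1)/2}$. Hence the $X_T$ norm of $\mathcal K_tF$ is at most $C_FT^{\varepsilon/2}$. By density, $\|Sa\|_{X_T}\to0$ as $T\to0$ for $a\in VMO^{-1}(\Omega)$. This proves (2).

*Uniqueness.* Two solutions $u,v$ as in (3) have $X_\tau$ norms below $1/(2C_1)$ for small $\tau$. By the bilinear estimate they agree on $(0,\tau)$. After time $\tau$ both are bounded, so
$$\|(u-v)(t)\|_\infty\le C_{\tau,u,v}\int_\tau^t(t-s)^{-1/2}\|(u-v)(s)\|_\infty\,ds .$$
Gronwall's lemma gives $u=v$.

*The equation and the boundary condition.* For bounded, compactly supported $F$ and $G$, the $L^2$ theory shows that $u=\mathcal K_tF-\mathcal IG$ is divergence free and satisfies (1.1) with $G$ in place of $u\otimes u$. For $F\in BMO$ and $G$ a multiple of a field satisfying (5.2), truncate both. By Proposition 7 and Lemma 9, the resulting fields converge a.e. On compact sets they are bounded by $Ct^{-1/2}\log(2+1/t)$. So both properties pass to the limit. The boundary estimate follows from (5.1) and Lemma 9. ∎

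## 6. The data space is the largest possible

The following proposition applies to $u=Sa$, by the last paragraph with $G=0$. It therefore gives the lower bound in Theorem 1(2).

**Proposition 11.** Let $\|u\|_{X_\infty}\le1$, and let $a$ be a linear functional on $\mathcal V$. Suppose that
$$\langle a,Z(0)\rangle=-\iint u\cdot(\partial_t+\Delta)Z$$
for all test fields. Then $a\in BMO^{-1}(\Omega)$ and $\|a\|\le C$.

*Proof.* By the Hahn–Banach theorem and $\mathcal H^1$–$BMO$ duality, it suffices to prove
$$
|\langle a,\zeta\rangle|\le C\|\nabla\zeta\|_{\mathcal H^1(\mathbb R^n)},\qquad\zeta\in\mathcal V. \tag{6.1}
$$

*A basic estimate.* Fix a closed ball $B$. Choose $\varphi\in C_c^\infty(B)$, not necessarily positive, with integral $1$ and vanishing first moments. Write $\varphi_\tau=\tau^{-n}\varphi(\cdot/\tau)$ and $Z(t)=\varphi_{\sqrt t}*\zeta$. Then $Z$ is $C^1$ up to $t=0$, and
$$(\partial_t+\Delta)Z=t^{-1/2}\sum_j(\gamma_j)_{\sqrt t}*\partial_j\zeta,\qquad\gamma=\nabla\varphi-\tfrac12y\varphi,\qquad\int\gamma=0 .$$
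Tent-space duality and the area-function bound on $\mathcal H^1$ [St, Chapters III–IV] give
$$\iint|u|\,|(\partial_t+\Delta)Z|\le C\|\nabla\zeta\|_{\mathcal H^1}.$$
Suppose that $\operatorname{supp}\zeta+\tau B\subset\Omega$ for $0\le\tau\le\sqrt T$. Cutting $Z$ off on $(T/2,T)$ gives a test field, and hence
$$
|\langle a,\zeta\rangle|\le C\|\nabla\zeta\|_{\mathcal H^1}+CT^{-1/2}\|\zeta\|_1. \tag{6.2}
$$

*Graph domains.* Take $B$ inside the cone $\{y_n>M|y'|\}$ and let $T\to\infty$.

*Bounded domains.* Choose a finite partition of unity $\chi_j$ on $\overline\Omega$, with $\Omega\cap\operatorname{supp}\chi_j$ contained in a small interior ball or boundary cylinder $U_j$. We can arrange that $U_j+\tau B^j\subset\Omega$ for $0\le\tau\le1$, for some closed ball $B^j$. Let $\mathcal B_j$ be the Bogovskiĭ operator on $U_j$, and put
$$\zeta_j=\chi_j\zeta-\mathcal B_j(\zeta\cdot\nabla\chi_j),\qquad L\zeta=\zeta-\sum_j\zeta_j=\sum_j\mathcal B_j(\zeta\cdot\nabla\chi_j).$$
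These fields belong to $\mathcal V$. With $p=n/(n-1)$,
$$\|\zeta\|_p\le C\|\nabla\zeta\|_{\mathcal H^1},\qquad\|L\zeta\|_{W^{k+1,p}}\le C\|\zeta\|_{W^{k,p}}\quad(k=0,1).$$

Smooth cutoffs preserve the local Hardy space. That space contains compactly supported $L^p$ functions, and its compactly supported elements of mean zero belong to $\mathcal H^1$. Hence the $\mathcal H^1$ norms of $\nabla\zeta_j$ and $\nabla L\zeta$ are at most $C\|\nabla\zeta\|_{\mathcal H^1}$.

Now (6.2) with $T=1$ bounds the pairings of $a$ with $\zeta-L\zeta$ and with $L\zeta-L^2\zeta$. Testing with $L^2\zeta$ times a time cutoff gives
$$|\langle a,L^2\zeta\rangle|\le C\|L^2\zeta\|_{W^{2,1}}\le C\|\zeta\|_p .$$
This proves (6.1).

*Exterior domains.* Scale so that $\mathbb R^n\setminus\Omega\subset B_{1/2}$. Take $\chi\in C_c^\infty(B_3)$ equal to $1$ near $\overline{B_2}$. Let $\mathcal B$ be the Bogovskiĭ operator on $B_3\setminus\overline{B_2}$. The field $\chi\zeta-\mathcal B(\zeta\cdot\nabla\chi)$ is handled by the bounded case in $\Omega\cap B_3$, which used no boundary condition on $u$. So we may assume that $\zeta=0$ on $B_2$.

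Take $B=\overline{B_1}$. With $\Psi$ as in (3.3), replace $Z$ by $Z-\xi$, where
$$\xi=\beta(t)\operatorname{div}\big(\chi(y/\sqrt t)\,\Psi[Z(t)]\big).$$
Here $\beta$ is smooth, equal to $0$ for $t\le1/2$ and to $1$ for $t\ge1$. The field $Z-\xi$ is divergence free and vanishes on $B_1$ at all times. Moreover,
$$\iint|u|\,|(\partial_t+\Delta)\xi|\le C\int_0^\infty t^{(n-1)/2}\big(\|Z\|_\infty+t^{1/2}\|\nabla Z\|_\infty+t\|\nabla^2Z\|_\infty+t\|\partial_tZ\|_\infty\big)\frac{dt}t .$$

Write $\zeta=\sum_j\partial_jE*\partial_j\zeta$, where $\Delta E$ is the Dirac mass. The right side is then bounded by finitely many integrals
$$\int_0^\infty\|\kappa(\cdot/\tau)*\nabla\zeta\|_\infty\frac{d\tau}\tau,$$
where $\kappa$ is Lipschitz and $|\kappa(y)|\le C(1+|y|)^{-1}$. For an $\mathcal H^1$ atom of radius $r$ in place of $\nabla\zeta$, the norm in the integrand is at most $C\min(\tau/r,r/\tau)$. So each integral is at most $C\|\nabla\zeta\|_{\mathcal H^1}$.

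Finally, $\|\xi(t)\|_1\le C\|\zeta\|_1$, so the time cutoff again costs at most $CT^{-1/2}\|\zeta\|_1$. Letting $T\to\infty$ proves (6.1). ∎
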